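\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\GR}{\Gamma_{\mathbb{R}}}
\newcommand{\Cl}{\mathrm{Cl}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Single-class genera of binary lattices]{Single-Class Genera of Binary Lattices over Totally Real Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The enumeration of single-class genera of positive definite lattices by \textsc{Lorch} and \textsc{Kirschmer}, and its extension to number fields, are restricted to dimension $\geq 3$. We treat dimension $2$, unconditionally and over all totally real fields at once. We show that a definite binary lattice has class number greater than $10^{-13}\Delta^{1/80}$, where $\Delta$ is its absolute discriminant, and that a single-class binary lattice can exist only over a field of degree at most $220$. Hence there are, up to similarity, only finitely many definite single-class lattices of dimension $\geq 2$ over all totally real fields together, and they lie in an explicit range. The exponent $1/80$ improves to the optimal $1/2+o(1)$ when the root discriminant tends to infinity.
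\end{abstract}

\maketitle

\section{Introduction}

A lattice is called single-class if it is determined up to isometry by its completions. Completing work of \textsc{Watson}, \textsc{Lorch} and \textsc{Kirschmer} \cite{LK} listed all primitive positive definite single-class $\Z$-lattices of dimension $\geq 3$. In dimension $2$ they rely on a list of \textsc{Voight} \cite{Vo}, whose completeness rested on the Generalized Riemann Hypothesis (GRH). They close by proposing to pass to number fields.

In dimension $\geq 3$ this has been done. \textsc{Pfeuffer} \cite{Pf71} had shown that only finitely many totally real fields admit definite single-class lattices of such dimension. The lattices themselves, finite in number up to similarity, are enumerated in \cite{KL,Ki}.

Dimension $2$ is different, because the mass formula then contains the value $L(1,\chi)$ of a quadratic Hecke $L$-function. Finiteness over a fixed field is classical, cf.\ \cite{Pf79,EE}. For varying fields the basic estimates are those of \textsc{Stark} \cite{St} and \textsc{Odlyzko} \cite{Od75}. For general fields of degree $n$, a possible real zero close to $1$ costs a factor of the size of $n!$ in these estimates, and this is too much to bound $n$. Accordingly, finiteness statements for binary lattices over all totally real fields have assumed GRH; a recent instance is \cite[Corollary~1.6]{He}.

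In 2026, OpenAI \cite{OAI1} excluded Landau--Siegel zeros over $\Q$ by means of an interpolation determinant. \textsc{Banks} \cite{Ba} extended this to quadratic characters of a fixed base field, with a constant depending on that field; he reports the same result as obtained independently by \textsc{Frei} and \textsc{Kai}. Zero-free half-planes have also been announced, over $\Q$ in \cite{OAI2} and over all number fields in \cite{Li} and in a second preprint discussed in \cite{Ba}. The latter would provide a substitute for Proposition~\ref{prop:L1} below. We assume none of these results. We do adapt the method of \cite{OAI1}, with full proofs and with explicit control of the base field.

\subsection{Statement of results}

Let $F$ be a totally real field of degree $n$ and discriminant $D$. Let $L$ be a totally positive definite binary lattice over its ring of integers, with volume ideal $\mathfrak v(L)$, norm ideal $\mathfrak n(L)$ and class number $h(L)$. Its \emph{absolute discriminant}
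\[
\Delta(L):=D\cdot\Nm\bigl(4\,\mathfrak v(L)\,\mathfrak n(L)^{-2}\bigr)
\]
does not change under scaling. For $F=\Q$ it is $|b^2-4ac|$, where $ax^2+bxy+cy^2$ is the primitive form belonging to $L$. We write $K=F(\sqrt{-\det L})$, and $D_K$ for the absolute value of the discriminant of $K$.

\begin{theorem}\label{thm:main}
For every $F$ and every $L$ as above,
\[
h(L)>10^{-13}\,\Delta(L)^{1/80}.
\]
If $L$ is single-class, then $n\leq 220$, $D_K/D<10^{370}$ and $\Delta(L)<10^{1040}$.
\end{theorem}

\begin{corollary}\label{cor:finite}
Over all totally real fields together, there are up to similarity only finitely many definite binary lattices of any given class number, and they can be determined effectively. Consequently, there are up to similarity only finitely many definite single-class lattices of dimension $\geq 2$.
\end{corollary}

The range of dimensions cannot be enlarged, since every lattice of dimension $1$ is single-class. Our second theorem gives the true size of $h(L)$ when the root discriminant is large.

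\begin{theorem}\label{thm:asymp}
For every $\varepsilon>0$ there is an effectively computable constant $C(\varepsilon)$, independent of $F$ and $L$, such that
\[
\bigl|\log h(L)-\tfrac12\log\Delta(L)\bigr|\leq\varepsilon\log\Delta(L)+C(\varepsilon)\,n .
\]
In particular, $h(L)=\Delta(L)^{1/2+o(1)}$ as $\Delta(L)^{1/n}\to\infty$. This condition cannot be weakened to $\Delta(L)\to\infty$: there is a sequence of lattices with $\Delta(L)\to\infty$ and $h(L)=O(\Delta(L)^{0.46})$.
\end{theorem}

For $F=\Q$ our constants are small enough to meet the range of an existing computation. Section~\ref{sec:Z} thus removes GRH from the two-dimensional list in \cite{LK}. That special case also follows from \cite{OAI2}, so there we claim only an independent proof. For $F\neq\Q$ we do not produce the list. Theorem~\ref{thm:main} reduces it to a finite search, but one far too large to carry out, and we do not expect the numbers $220$ and $1/80$ to be optimal.

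\section{Preliminaries}

\subsection*{Genera of lattices}

Let $\oo$ be the ring of integers of $F$. The letter $\pp$ denotes a prime ideal of $\oo$, and $q$ always denotes its norm. Two lattices are \emph{similar} if they become isometric after one of the forms is multiplied by a totally positive element of $F$. Similar lattices have the same class number.

A totally positive definite binary space over $F$ is a totally imaginary quadratic extension $K/F$ with a form $x\mapsto c\,x\bar x$. For a lattice $L$ in $K$ put $\OO=\{x\in K: xL\subseteq L\}$. Then $\OO=\oo+\ff\OO_K$ for an ideal $\ff$ of $\oo$, and $L$ is an invertible $\OO$-ideal. Let $\dd$ be the discriminant of $K/F$, let $t$ be the number of its prime divisors, and let $\chi$ be the quadratic character of $K/F$. We put
\[
A:=D\,\Nm\dd=D_K/D\ \geq 3 .
\]
Since $L$ is locally principal over $\OO$, the ideal $4\mathfrak v(L)\mathfrak n(L)^{-2}$ is the discriminant $\dd\ff^2$ of $\OO$. Thus $\Delta(L)=A\,(\Nm\ff)^2$.

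\subsection*{The mass formula}

Let $h^+(L)$ be the number of proper isometry classes in the genus of $L$, so that $h^+(L)/2\leq h(L)\leq h^+(L)$. Let $w\geq2$ be the number of roots of unity in $\OO$. A superscript $1$ denotes the group of elements of relative norm $1$, and we put
\[
I_\pp:=[\OO_{K,\pp}^1:\OO_\pp^1],\qquad I:=\prod_\pp I_\pp .
\]
The following form of the mass formula is classical, cf.\ \cite{Sh}. We include the proof to fix the constants.

\begin{lemma}\label{lem:mass}
We have
\[
h^+(L)=\frac{2\,w\,I\,\sqrt A\;L(1,\chi)}{(2\pi)^n\,2^t}.
\]
Moreover, $h^+(L)$ is a multiple of $[\Cl(K):\mathcal A]$, where $\mathcal A$ is the group of classes of conjugation-invariant ideals of $K$. For $\OO=\OO_K$ the two numbers are equal.
\end{lemma}

\begin{proof}
The special orthogonal group is $K^1$. The lattice $L_\pp=x\OO_\pp$ has stabilizer $\OO_\pp^1$ in $K_\pp^1$, and it has the improper automorphism $y\mapsto x\bar y/\bar x$. Hence $h^+(L)$ is the order of the quotient $\mathcal C(\OO)$ of the finite adelic points of $K^1$ by $K^1\prod_\pp\OO_\pp^1$.

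The group $\mathcal C(\OO_K)$ consists of the ideals of relative norm $1$, modulo those generated by elements of $K^1$. By Hilbert's Theorem~90, $\mathfrak b\mapsto\mathfrak b/\bar{\mathfrak b}$ induces an isomorphism $\Cl(K)/\mathcal A\cong\mathcal C(\OO_K)$. Let $\mu_K$ be the group of roots of unity in $K$, and let $Q=[\OO_K^\times:\mu_K\oo^\times]$. The ideals of $F$ have index $2^t$ among the invariant ideals of $K$. The principal ideals of $F$ have index $[\mu_K:\{u/\bar u:u\in\OO_K^\times\}]=2/Q$ among the invariant principal ideals. Therefore $\#\mathcal A=2^{t-1}Q\,\#\Cl(F)$. The analytic class number formula reads
\[
\#\Cl(K)/\#\Cl(F)=Q\,\#\mu_K\,\sqrt A\,L(1,\chi)/(2\pi)^n ,
\]
and this settles the case $\OO=\OO_K$. In general, the surjection $\mathcal C(\OO)\to\mathcal C(\OO_K)$ has a kernel of order $I\,w/\#\mu_K$.
\end{proof}

\begin{lemma}\label{lem:conductor}
Let $\pp\mid\ff$, let $\ff_\pp$ be the $\pp$-part of $\ff$, and let $n_\pp$ be the local degree of $F$ at $\pp$. Then
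\[
I_\pp=\Nm\ff_\pp\,(1-\chi(\pp)/q)/\nu_\pp,
\]
where $1\leq\nu_\pp\leq2$ if $\pp\nmid2$, and $1\leq\nu_\pp\leq2^{1+n_\pp}$ if $\pp\mid2$. Moreover, $\Nm\ff\leq24^nI^3$.
\end{lemma}

\begin{proof}
We have $[\OO_{K,\pp}^\times:\OO_\pp^\times]=\Nm\ff_\pp(1-\chi(\pp)/q)$. Let $\nu_\pp$ be the index between the images of these two groups under the norm. It is at most the index of the squares in $\oo_\pp^\times$, which gives the first claim.

It follows that $\Nm\ff_\pp\leq8^{n_\pp}I_\pp$ for $\pp\mid2$, and $\Nm\ff_\pp\leq3I_\pp$ for $\pp\mid3$. For the other primes dividing $\ff$ we have $I_\pp\geq(q-1)/2\geq2$, so $\Nm\ff_\pp\leq\frac52I_\pp\leq I_\pp^3$. Now multiply these inequalities.
\end{proof}

\subsection*{Zeta and $L$-functions}

Put $\GR(s)=\pi^{-s/2}\Gamma(s/2)$. The function $\GR'/\GR$ is increasing for $s>0$, and
\begin{equation}\label{eq:gamma}
\frac{\GR'}{\GR}(1.04)<-1.5,\qquad \frac{\GR'}{\GR}(2)>-1,\qquad \frac{\GR'}{\GR}(3)<0 .
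\end{equation}
The completed functions
\[
\xi(s)=s(s-1)D^{s/2}\GR(s)^n\zeta_F(s),\qquad \Lambda(s)=A^{s/2}\GR(s+1)^nL(s,\chi)
\]
are entire of order $1$ and invariant under $s\mapsto1-s$. Their zeros lie in $0<\re s<1$. Hadamard's factorization gives, for real $s,s'\geq1$,
\begin{equation}\label{eq:hadamard}
\frac{\Lambda'}{\Lambda}(s)=\sum_\rho\re\frac1{s-\rho},\qquad
\frac{\Lambda(s')}{\Lambda(s)}=\prod_\rho\frac{|s'-\rho|}{|s-\rho|},
\end{equation}
where $\rho$ runs over the zeros of $\Lambda$. The same holds for $\xi$. In particular, both functions are increasing on $[1,\infty)$.

We also use \textsc{Weil}'s explicit formula in the form of \textsc{Odlyzko} and \textsc{Poitou}, see \cite{Po} and \cite[Section~2]{Od90}. We need it only for the test function $f(x)/\cosh(x/2)$, where
\[
f(x)=0.96\,e^{-x^2/100}+0.04\,e^{-|x|/25}.
\]
Both $f$ and its Fourier transform are positive, so the zeros of $\zeta_F$ contribute non-negatively. With Euler's constant $\gamma_0$, the result is
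\begin{equation}\label{eq:weil}
\begin{split}
\log D\geq{}&n(\gamma_0+\log4\pi+1)-n\int_0^\infty(1-f(x))\,\kappa(x)\,dx\\
&-4\int_0^\infty f(x)\,dx+\sum_\pp\sum_{k\geq1}\frac{4f(k\log q)\log q}{1+q^k},
\end{split}
\end{equation}
where $\kappa(x)=1/\sinh x+1/(2\cosh^2(x/2))$.

\section{Strategy}

By Lemma~\ref{lem:mass}, we must bound $\sqrt A\,L(1,\chi)/((2\pi)^n2^t)$ from below. For large $n$, inequality \eqref{eq:weil} makes $D^{1/n}$ larger than $(2\pi)^2$ by a fixed factor. This leaves an exponential margin in $n$, so any loss that is polynomial in $n$ and $\log A$ is affordable. We measure the loss by
\[
B:=2n\log A+4(n+2)^2\log4n .
\]

Section~\ref{sec:inert} shows that the primes inert in $K$ have logarithmic density at most $0.795$, up to an error of size $B$. Since $0.795<1$, this lets us compare $L(1,\chi)$ with $L(1+\frac1{10B},\chi)$ in Section~\ref{sec:lower}. The latter value is an Euler product, and we control it by the sum over primes in \eqref{eq:weil}. Section~\ref{sec:complete} then deduces the theorems.

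\section{Inert primes}\label{sec:inert}

Throughout this section $m=4n$. The use of three of the four conjugates in a biquadratic extension, the weighted determinant and the nearest-point argument are taken from \cite{OAI1}, which has $m=4$. To treat arbitrary $m$ with explicit constants, we apply the nearest-point argument inductively along a chain of faces.

\subsection{Interpolation}

Fix a positive integer $H$. The \emph{weight} of a monomial $x^\alpha y^\beta z^\gamma$ is $\alpha+H(\beta+\gamma)$. The weight of a polynomial is the largest weight of its monomials. It does not change when the variables are translated.

\begin{lemma}\label{lem:interp}
Let $\varphi:\Z^m\to\C^3$ be additive. Assume that for each subgroup $Y\subseteq\Z^m$, the dimension $s$ of the complex span of $\varphi(Y)$ satisfies $s=3$ or $\operatorname{rank}Y\leq ns$. Let $N,V$ be positive integers, put $T=mN$, and assume
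\[
V\geq T^n,\qquad HV^3\geq T^m .
\]
Then every complex function on $\Omega=\{0,\dots,N-1\}^m$ has the form $P\circ\varphi$ for a polynomial $P$ of weight at most $3mHV$.
\end{lemma}

\begin{proof}
Let $c:\Z^m\to\C$ be non-zero and supported in a translate of $\Omega$. We say that $c$ \emph{annihilates weight $W$} if $\sum_uc(u)P(\varphi(u))=0$ for all $P$ of weight at most $W$. This property is invariant under translation of $c$. Let $\Sigma$ be the support of $c$, let $\Pi$ be its convex hull, and let $r=\dim\Pi$. We show by induction on $r$ that $c$ does not annihilate weight $3rHV$. As $r\leq m$, the lemma follows by duality.

For $r=0$ take $P=1$. Let $r\geq1$, and translate so that $0\in\Sigma$. Let $U$ be the real span of $\Pi$, and let $Y=U\cap\Z^m$, a group of rank $r$. Some $r$ of the $m$ coordinates determine the points of $U$. Each coordinate takes at most $r(N-1)+1\leq T$ integer values on $r\Pi$. Hence $\#(r\Pi\cap Y)\leq T^r$.

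Choose $s$ of the variables $x,y,z$ that form coordinates on the span of $\varphi(Y)$. Consider the monomials in these variables in which $x$ has exponent at most $HV$, and $y,z$ have exponents at most $V$. Their number exceeds $HV^3\geq T^r$ if $s=3$, and it exceeds $V^s\geq T^{ns}\geq T^r$ otherwise. So some non-zero linear combination $P_0$ of them vanishes on $\varphi(r\Pi\cap Y)$. It has weight at most $3HV$. It does not vanish on all of $\varphi(Y)$, because this group contains a basis of its span and is thus Zariski dense in it.

Among the $v\in Y$ with $P_0(\varphi(v))\neq0$, choose one at minimal Euclidean distance from $r\Pi$. Let $v'$ be the point of $r\Pi$ nearest to $v$, and put $e=v-v'$. Then $0\neq e\in U$. Hence the face $\Pi'$ of $\Pi$ on which $\langle e,\cdot\rangle$ is maximal has dimension less than $r$, and $v'\in r\Pi'$. By Carath\'eodory's theorem, $v'/r$ is a convex combination of at most $r$ points of $\Sigma\cap\Pi'$. One of them, say $u_0$, has coefficient at least $1/r$. Therefore
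\[
v'-u_0+u\in r\Pi\qquad\text{for all }u\in\Sigma .
\]

Put $c'(u)=c(u)P_0(\varphi(v-u_0+u))$, so that $c'(u_0)\neq0$. Suppose that $c'(u)\neq0$. By the choice of $v$, the point $v-u_0+u$ has distance at least $|e|$ from $r\Pi$. So $v'-u_0+u$ is its nearest point in $r\Pi$, and this point maximizes $\langle e,\cdot\rangle$ on $r\Pi$. Since $v'$ does so too, we get $\langle e,u\rangle=\langle e,u_0\rangle$, that is, $u\in\Pi'$.

Thus $c'$ is supported in $\Pi'$. If $c$ annihilated weight $3rHV$, then $c'$ would annihilate weight $3(r-1)HV$, contrary to the induction hypothesis.
\end{proof}

Let $b$ be the least rational prime with $\sqrt b\notin F$. If $F$ contains the square roots of the first $k$ primes, then $2^k\leq n$. Bertrand's postulate therefore gives $b\leq2n$. The field $E=K(\sqrt b)\subset\C$ is biquadratic over $F$. Let $\tau_1,\tau_2$ be the two extensions to $E$ of the conjugation of $K/F$.

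\begin{lemma}\label{lem:rank}
Let $\epsilon_1,\dots,\epsilon_m$ be a $\Q$-basis of $E$, and put $\theta_u=\sum_j u_j\epsilon_j$ for $u\in\Z^m$. Then $\varphi(u)=(\theta_u,\tau_1\theta_u,\tau_2\theta_u)$ satisfies the assumption of Lemma~\ref{lem:interp}.
\end{lemma}

\begin{proof}
Consider an $F$-hyperplane in $E$. It is the kernel of $\theta\mapsto\mathrm{Tr}_{E/F}(\lambda\theta)$ for some $\lambda\neq0$. The restrictions to it of the four automorphisms of $E/F$ satisfy exactly one linear relation up to scalars, because the matrix of conjugates of an $F$-basis of $E$ is invertible. The coefficients of this relation are the conjugates of $\lambda$, so none of them vanishes. Hence the restrictions of $1,\tau_1,\tau_2$ are linearly independent.

It follows that the $F$-linear map $\theta\mapsto(\theta,\tau_1\theta,\tau_2\theta)$ takes any three $F$-independent elements to $\C$-independent vectors. If the $\theta_u$ with $u\in Y$ span an $F$-space of dimension $k$, we conclude that $s=\min(k,3)$, while $\operatorname{rank}Y\leq nk$.
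\end{proof}

\subsection{The determinant}

\begin{proposition}\label{prop:inert}
For all $X\geq1$,
\[
S(X):=\sum_{\substack{\pp\text{ inert in }K\\ q\leq X}}\frac{\log q}{q}\leq0.795\log X+B-\tfrac12\log A .
\]
\end{proposition}

\begin{proof}
\emph{The parameters.} Put $H=1000\,m^{m+3}$. Let $N$ be the least integer with $T=mN\geq(X^{3/4}H)^{1/n}$, and put
\[
V=\bigl\lceil(T^m/H)^{1/3}\bigr\rceil,\qquad M=N^m .
\]
From $T^n\geq X^{3/4}H$ and $m\leq H^{1/n}$ we obtain
\begin{equation}\label{eq:param}
V\geq T^n\geq H,\quad V\geq X,\quad T^m\leq HV^3\leq2m^mM,\quad T\leq2(X^{3/4}H)^{1/n}.
\end{equation}

The successive minima of $\OO_K\subset\C^n$ for the maximum norm are at least $1$. By Minkowski's second theorem, their product is at most $(2/\pi)^n\sqrt{D_K}\leq A$. So $K$ has a $\Q$-basis of integers $\omega_i$ whose conjugates all have absolute value at most $A$. We apply Lemma~\ref{lem:rank} to the basis of $E$ formed by the $\omega_i$ and the $\omega_i\sqrt b$. For $u\in\Omega$, all conjugates of $\theta_u$ then have absolute value at most
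\[
R:=TA\sqrt{2n}.
\]

\emph{Choice of the rows.} To a monomial we attach the row of its $M$ values at the points $\varphi(u)$, $u\in\Omega$. Go through the monomials in order of increasing weight, and keep a monomial if its row is independent of the rows kept before. By Lemma~\ref{lem:interp} we keep exactly $M$ monomials, all of weight at most $3mHV$. Their rows have a determinant $\Theta\in\OO_E\setminus\{0\}$.

Each kept monomial $x^\alpha y^\beta z^\gamma$ has $\beta+\gamma\leq3mV$. This leaves at most $5m^2V^2$ possibilities for $(\beta,\gamma)$. If we arrange the kept monomials by increasing $\alpha$, the $j$-th one therefore has $\alpha+1\geq j/(5m^2V^2)$. By \eqref{eq:param}, the mean value $a$ of $\alpha+1$ satisfies
\begin{equation}\label{eq:mean}
a\geq\frac{M}{10m^2V^2}\geq\frac{HV}{20m^{m+2}}=50mV .
\end{equation}
The total degrees of the kept monomials thus add up to at most $M(a+3mV)\leq1.06Ma$. Hadamard's inequality, applied at all $4n$ embeddings of $E$, gives
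\begin{equation}\label{eq:upper}
\tfrac14\log|\Nm_{E/\Q}\Theta|\leq n\bigl(\tfrac12M\log M+1.06\,Ma\log R\bigr).
\end{equation}

\emph{Divisibility.} Let $\pp$ be inert in $K$, with $q>H$. Since $H>(2n)^n$, the prime $\pp$ does not divide $2b$. For $\theta=\theta'+\theta''\sqrt b$ with $\theta',\theta''\in\OO_K$ we have
\[
\theta^q\equiv\overline{\theta'}\pm\overline{\theta''}\sqrt b\pmod{\pp\OO_E},
\]
with a sign that depends only on $\pp$. So one of the polynomials $x^q-y$ and $x^q-z$, say the first, takes values in $\pp\OO_E$ at all points $\varphi(u)$.

Replace each kept monomial $x^\alpha y^\beta z^\gamma$ by
\[
x^{\alpha-jq}(x^q-y)^jy^\beta z^\gamma,\qquad j=\lfloor\alpha/q\rfloor .
\]
As $q>H$, this adds monomials of strictly smaller weight, whose rows are linear combinations of earlier kept rows. Hence the determinant is unchanged. The new row has entries in $\pp^j\OO_E$. It follows that $\Theta\in\pp^{k_\pp}\OO_E$, where
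\[
k_\pp=\sum\lfloor\alpha/q\rfloor\geq\sum\Bigl(\frac{\alpha+1}q-1\Bigr)=M\Bigl(\frac aq-1\Bigr)
\]
and the sums run over the kept monomials.

\emph{Comparison.} The ideal $\pp\OO_E$ has norm $q^4$. Comparing with \eqref{eq:upper} and dividing by $Ma$, we find
\[
\sum_{\substack{\pp\text{ inert}\\H<q\leq X}}\frac{\log q}q\leq1.06\,n\log R+\frac{n\log M}{2a}+\frac1a\sum_{q\leq X}\log q ,
\]
where the last sum is over all $\pp$ of norm at most $X$. We have $a\geq200nV$ by \eqref{eq:mean}, and $\log M\leq4\log T^n\leq4V$. Chebyshev's bound gives $\sum_{q\leq X}\log q\leq nX\log4\leq nV\log4$. So the last two terms add up to less than $1$.

The primes with $q\leq H$ contribute at most $n\sum_{p\leq H}(\log p)/p$ to $S(X)$, where $p$ runs over rational primes. This is less than $n\log H$ by \cite[(3.24)]{RS}. Finally, \eqref{eq:param} and $2\sqrt{2n}\leq m$ give
\[
n\log R\leq\tfrac34\log X+\log H+n\log m+n\log A ,
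\]
and $\log H\leq(4n+8)\log m$. Altogether,
\begin{align*}
S(X)&\leq0.795\log X+1.06\,n\log A+(n+1.06)\log H+1.06\,n\log m+1\\
&\leq0.795\log X+(2n-\tfrac12)\log A+4(n+2)^2\log m .\qedhere
\end{align*}
\end{proof}

\section{Lower bounds for the mass}\label{sec:lower}

From now on,
\[
\eta:=\frac1{10B},\qquad\sigma:=1+\eta .
\]
Since $(n+2)^2\geq8n$, we have $n\eta<1/400$.

\subsection{The value at $s=1$}

\begin{proposition}\label{prop:L1}
We have $\displaystyle L(1,\chi)\geq\frac{L(\sigma,\chi)}{10}=\frac{\zeta_K(\sigma)}{10\,\zeta_F(\sigma)}$.
\end{proposition}

\begin{proof}
Only inert primes contribute positively to $(L'/L)(\sigma,\chi)$. By Proposition~\ref{prop:inert},
\[
\frac{L'}L(\sigma,\chi)\leq\sum_{\pp\text{ inert}}\frac{\log q}{q^\sigma}
=\eta\int_1^\infty\frac{S(X)}{X^{1+\eta}}\,dX\leq\frac{0.795}\eta+B-\tfrac12\log A .
\]
The gamma factor of $\Lambda$ is decreasing at $\sigma$ by \eqref{eq:gamma}. Hence
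\[
\eta\,\frac{\Lambda'}\Lambda(\sigma)\leq0.795+\eta B=0.895 .
\]
For a zero $\rho$ of $\Lambda$ put $z_\rho=\eta/(\sigma-\rho)$. Then $0<\re z_\rho<1$, because $\re\rho<1$. Now \eqref{eq:hadamard} yields
\[
\frac{\Lambda(1)}{\Lambda(\sigma)}=\prod_\rho|1-z_\rho|\geq\prod_\rho(1-\re z_\rho)\geq1-\sum_\rho\re z_\rho\geq0.105 .
\]
By \eqref{eq:gamma} again, $(\GR(2+\eta)/\GR(2))^n\geq e^{-n\eta}>0.99$. As $A^{\eta/2}\geq1$, the claim follows.
\end{proof}

\subsection{The base field}

The next step follows the idea of \cite{Od75}: primes of small norm make $\zeta_F$ large, but they also force $D$ to be large.

\begin{lemma}\label{lem:zeta}
We have $\log\zeta_F(1.04)\leq0.442\,(\log D-4.03\,n+38.04)$. In particular,
\begin{equation}\label{eq:degree}
4.03\,n\leq\log D+38.04 .
\end{equation}
\end{lemma}

\begin{proof}
For $x\geq0$ we have $1-f(x)\leq0.0096x^2+0.0016x$. Moreover,
\[
\int_0^\infty x^2\kappa(x)\,dx=\frac72\zeta(3)+\frac{\pi^2}3<7.498,\qquad
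\int_0^\infty x\kappa(x)\,dx=\frac{\pi^2}4+2\log2<3.854 .
\]
So the first integral in \eqref{eq:weil} is less than $0.0782$. Further, $\gamma_0+\log4\pi+1>4.1082$ and $4\int_0^\infty f=19.2\sqrt\pi+4<38.04$. The double sum $Z$ in \eqref{eq:weil} therefore satisfies $Z\leq\log D-4.03n+38.04$.

It remains to show that $\log\zeta_F(1.04)=\sum_{\pp,k}q^{-1.04k}/k$ is at most $0.442Z$. With $y=k\log q$, the term of $Z$ indexed by $(\pp,k)$ is $q^{-1.04k}/k$ multiplied by
\[
\frac{4yf(y)e^{y/25}}{1+e^{-y}} .
\]
For $\log3\leq y\leq15$ this factor is at least $3$. Indeed, the log-concave function $0.96\,ye^{-y^2/100}$ exceeds $1$ at both endpoints. For $y\geq15$ the factor is at least $2.4/(1+e^{-15})$. In both cases it exceeds $1/0.442$.

The only terms left have $q=2$ and $k=1$. We treat each of them together with the term $k=2$ of the same prime. Since $f(\log2)>f(\log4)>0.97$, it suffices to note that
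\[
0.442\cdot4\cdot0.97\cdot\bigl(\tfrac13+\tfrac15\bigr)\log2>0.63>\tfrac12+\tfrac18 .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:h}
We have $\displaystyle h(L)\geq\frac{I\,A^{0.038}}{4.3\cdot10^7\,B}$.
\end{proposition}

\begin{proof}
From $\xi(\sigma)\leq\xi(1.04)$ and \eqref{eq:gamma} we get
\[
\zeta_F(\sigma)\leq\frac{1.04\cdot0.04}\eta\,D^{0.02}e^{-1.5n(0.04-\eta)}\zeta_F(1.04)
\leq0.42\,B\,D^{0.02}e^{-0.06n}\zeta_F(1.04).
\]
Since $0.06+0.442\cdot4.03>1.84>\log2\pi$, Lemma~\ref{lem:zeta} gives
\begin{equation}\label{eq:zetaF}
(2\pi)^n\zeta_F(\sigma)\leq0.42\,e^{16.82}B\,D^{0.462}.
\end{equation}

Next, $q^{0.462}\geq2(1-q^{-\sigma})$ for every $q\geq2$. This is clear for $q\geq5$, and for $q=2,3,4$ it is checked directly, using $\sigma<1.003$. Keeping only the ramified primes in the Euler product of $\zeta_K$, we obtain
\begin{equation}\label{eq:ram}
(\Nm\dd)^{1/2}\,2^{-t}\,\zeta_K(\sigma)\geq(\Nm\dd)^{0.038}.
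\end{equation}

Lemma~\ref{lem:mass} with $w\geq2$, Proposition~\ref{prop:L1}, \eqref{eq:zetaF} and \eqref{eq:ram} now show that
\[
h(L)\geq\frac{2I\sqrt A\,L(1,\chi)}{(2\pi)^n2^t}
\geq\frac{I\,D^{1/2}(\Nm\dd)^{0.038}}{5\,(2\pi)^n\zeta_F(\sigma)}
\geq\frac{I\,A^{0.038}}{2.1\,e^{16.82}B},
\]
and $2.1\,e^{16.82}<4.3\cdot10^7$.
\end{proof}

\section{Completing the proofs}\label{sec:complete}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\ell=\log A+47$. As $D\leq A$, inequality \eqref{eq:degree} gives $n+2\leq\ell/4$. Hence
\begin{equation}\label{eq:B}
B\leq\ell^2\bigl(\tfrac12+\tfrac14\log\ell\bigr).
\end{equation}
From $\log\ell\leq5+\ell/400$ we get $\frac12+\frac14\log\ell\leq1.75\,e^{\ell/2800}$. Also $\ell^2\leq3\cdot10^4e^{0.0043\ell}$. Therefore
\[
B\leq5.25\cdot10^4\,e^{0.00466\,\ell}\leq7\cdot10^4A^{0.038-1/30},
\]
and Proposition~\ref{prop:h} yields $h(L)\geq IA^{1/30}/(3.01\cdot10^{12})$.

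By Lemma~\ref{lem:conductor} and \eqref{eq:degree},
\[
\Delta(L)=A(\Nm\ff)^2\leq576^nAI^6\leq e^{60}A^{2.58}I^6 .
\]
So $\Delta(L)^{1/80}\leq2.12\,A^{1/30}I$, and the first claim follows.

Now let $h(L)=1$. The first claim gives $\Delta(L)<10^{1040}$. Proposition~\ref{prop:h} and \eqref{eq:B} give
\[
0.038\log A\leq\log\Bigl(4.3\cdot10^7\,\ell^2\bigl(\tfrac12+\tfrac14\log\ell\bigr)\Bigr).
\]
At $\log A=850$ the left side is $32.3$ and the right side is less than $32$. Beyond this point the left side grows faster. Thus $\log A<850$, which implies $A<10^{370}$. By \eqref{eq:degree} it also implies $n\leq220$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
A bound on $h(L)$ gives explicit bounds on $A$ and $\Nm\ff$, and hence on $D_K\leq A^2$. By Hermite's theorem this leaves a finite, computable set of pairs $(K,\OO)$; note that $K$ determines $F$. The similarity class of $L$ is determined by its class in the finite group $\mathrm{Pic}(\OO)$, and the class number of each candidate can be computed. For single-class lattices of dimension $\geq3$, finiteness is the result of \cite{Pf71,KL,Ki} quoted in the introduction.
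\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
Let $0<\varepsilon\leq1$. We call a quantity \emph{negligible} if its logarithm is $O(\varepsilon\log\Delta(L))+O_\varepsilon(n)$, where the first constant is absolute and both are effective. Since $\Delta(L)^{1/2}=\sqrt A\,\Nm\ff$, Lemma~\ref{lem:mass} reduces the first claim to showing that $w$, $2^t$, $I/\Nm\ff$ and $L(1,\chi)$ are negligible.

The degree of $\Q(e^{2\pi i/w})$ is at least $\sqrt{w/2}$ and at most $2n$, so $w\leq8n^2$. Only $O_\varepsilon(n)$ primes of $F$ have $q^\varepsilon<4$. Hence an ideal $\mathfrak a$ with $k$ prime divisors satisfies $4^k\leq e^{O_\varepsilon(n)}(\Nm\mathfrak a)^\varepsilon$. This deals with $2^t$, and by Lemma~\ref{lem:conductor} also with $I/\Nm\ff$.

From $\Lambda(1)\leq\Lambda(1+\varepsilon)$ and \eqref{eq:gamma} we get
\begin{equation}\label{eq:Lupper}
L(1,\chi)\leq A^{\varepsilon/2}\zeta_F(1+\varepsilon)\leq A^{\varepsilon/2}\zeta(1+\varepsilon)^n .
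\end{equation}
In the other direction,
\[
\zeta_F(\sigma)\leq20\,B\,D^{\varepsilon/2}\zeta(1+\varepsilon)^n .
\]
This follows from $\xi(\sigma)\leq\xi(1+\varepsilon)$ if $\eta\leq\varepsilon$, and it is trivial otherwise. As $B$ is negligible, Proposition~\ref{prop:L1} shows that $L(1,\chi)$ is negligible too. This proves the first claim.

\textsc{Martinet} \cite{Ma} constructed totally real fields $F$ of unbounded degree with $D^{1/n}<1059$. For these take $K=F(\sqrt{-1})$, and let $L=\OO_K$ with the norm form. Then $I=1$ and $\Delta(L)=A\leq4236^n$, and $\Delta(L)\to\infty$. By \eqref{eq:Lupper} with $\varepsilon=0.04$ and Lemma~\ref{lem:zeta}, we have $\log L(1,\chi)\leq1.465n+17$. Lemma~\ref{lem:mass} now gives
\[
h(L)=O\bigl(n^2e^{-0.37n}\Delta(L)^{1/2}\bigr)=O\bigl(\Delta(L)^{0.46}\bigr),
\]
because $\Delta(L)^{0.04}\leq e^{0.34n}$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} also bounds the \emph{regular} binary lattices, that is, those which represent every number represented by their genus. Such a lattice $L$ is known to be single-class, cf.\ \cite{CI}, and the argument is short. Let $L'\subset K$ lie in the genus of $L$. By Chebotarev's theorem there is $x\in L'$ such that $xL'^{-1}$ is a prime $\mathfrak P$ of $\OO$, prime to $\ff$ and split over $F$. By regularity there is $y\in L$ with $y\bar y=x\bar x$. Comparing norms shows that $yL^{-1}$ is $\mathfrak P$ or $\bar{\mathfrak P}$. Hence $L=(y/x)L'$ or $L=(y/\bar x)\bar L'$, and $L\cong L'$. In particular, the binary ADC lattices of \cite{He}, which are regular, are finite in number up to similarity without GRH.
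\end{remark}

\section{Single-class lattices over $\Z$}\label{sec:Z}

We use the following unconditional computation of \textsc{Elsenhans}, \textsc{Kl\"uners} and \textsc{Nicolae} \cite[Theorem~1]{EKN}. Exactly $1555$ imaginary quadratic fields with $D_K\leq A_0:=3.1\cdot10^{20}$ have a class group of exponent at most $8$. All of them have $D_K\leq430950520$. The exponent divides $4$ for $268$ of them, and these have $D_K\leq435435$.

\begin{corollary}\label{cor:Z}
Let $L$ be a positive definite binary $\Z$-lattice. If $h(L)\leq2$, then $K$ is one of these $1555$ fields. If $h(L)=1$, then $K$ is one of the $268$ fields.
\end{corollary}

\begin{proof}
Here $n=1$, $A=D_K$ and $B<2\log A+50$. Since $\zeta(\sigma)\leq1+1/\eta$, Proposition~\ref{prop:L1} gives
\[
L(1,\chi)\geq\frac1{200\log A+5010}.
\]
Suppose that $A>A_0$. The product of the first $17$ primes exceeds $6A_0$, so $A\geq6^{t-16}A_0$ whenever $t\geq17$. In all cases, therefore, $2^t\leq2^{16}(A/A_0)^{0.39}$. Lemma~\ref{lem:mass} gives
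\[
h^+(L)\geq\frac{2\sqrt{A_0}}{2^{16}\pi}\cdot\frac{(A/A_0)^{0.11}}{200\log A+5010}.
\]
The right side is increasing in $A$, and it exceeds $11$ at $A=A_0$. So $h(L)\leq2$ forces $A\leq A_0$.

The square of an invariant ideal of $K$ is principal. By Lemma~\ref{lem:mass}, the exponent of $\Cl(K)$ therefore divides $2h^+(L)$. It is at most $8$ if $h(L)\leq2$, and it divides $4$ if $h(L)=1$.
\end{proof}

The search in \cite{Vo} covers the range $D_K\leq435435$, and GRH served only to exclude a further field of large discriminant. By Corollary~\ref{cor:Z} there is no such field. The classification of \cite{LK} is thus complete in every dimension $\geq2$.

\end{document}
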